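# Global strong solutions of the Maxwell–Schrödinger and Maxwell–Pauli equations: bounded domains and many particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional Maxwell–Schrödinger system in a perfectly conducting cavity is globally well-posed in $H^2$ for data of any size. The cavity may be any bounded convex or $C^{1,1}$ domain. The solution is unique among all finite-energy weak solutions, and every weak solution conserves energy. The proof also covers $N$ particles with Coulomb forces and spin, in a cavity or in $\mathbb R^3$, below the threshold of energetic stability. The main step is a linear theorem: the magnetic Schrödinger and Pauli propagators preserve $H^2$ under only those bounds on the field that the energy provides.

## 1. Introduction

### 1.1. The system

Throughout, $\Omega$ is either $\mathbb R^3$ or a bounded domain in $\mathbb R^3$ that is convex or $C^{1,1}$. Fix $N\ge1$ and $\gamma,\nu\in\{0,1\}$. The parameter $\gamma$ switches on spin, and $\nu$ switches on the self-consistent electrostatic potential.

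Let $\mathcal H=L^2(\Omega^N)$ if $\gamma=0$, and $\mathcal H=L^2(\Omega^N;(\mathbb C^2)^{\otimes N})$ if $\gamma=1$. Its norm is $\|\cdot\|$, and inner products are antilinear in the first slot. Put $H_0=-\frac12\sum_j\Delta_j$ with Dirichlet conditions, and $\|f\|_{\mathcal H^s}=\|(1+H_0)^{s/2}f\|$. Thus $\mathcal H^1=H^1_0$ and $\mathcal H^2=H^2\cap H^1_0$.

Let $W$ be a real function on $\Omega^N$ with $\|Wf\|\le C\|f\|_{\mathcal H^1}$. By Hardy's inequality, $W$ may be a bounded function plus any finite combination of Coulomb terms $|x_j-x_k|^{-1}$ and $|x_j-R|^{-1}$. With $\sigma_j$ the Pauli matrices of particle $j$, set
$$H[A]=\tfrac12\sum_{j=1}^N\big(D_j^2-\gamma\,\sigma_j\cdot\operatorname{curl}A(x_j)\big)+W,\qquad D_j=-i\nabla_j-A(x_j).$$
Write $(g,f)_j(x)$ for the inner product in spin and in all variables except $x_j=x$. Define
$$\mathcal J_A(g,f)=\tfrac12\sum_j\big[(g,D_jf)_j+(D_jg,f)_j+\gamma\operatorname{curl}(g,\sigma_jf)_j\big].$$
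The charge and current densities are $\rho=\sum_j(\psi,\psi)_j$ and $J=\mathcal J_A(\psi,\psi)$. In the Coulomb gauge $\operatorname{div}A=0$, the system is
$$i\partial_t\psi=\Big(H[A]+\sum_j\phi(x_j)\Big)\psi,\qquad \partial_t^2A+\operatorname{curl}\operatorname{curl}A=\mathbb PJ,\qquad-\Delta\phi=\nu\rho. \tag{MS}$$
The boundary conditions are $\psi=0$, $\phi=0$ and $n\times A=0$. In $\mathbb R^3$, $\phi$ is the Newtonian potential. The operator $\mathbb P$ is the orthogonal projection onto $\mathbf V^0=\{a\in L^2(\Omega;\mathbb R^3):\operatorname{div}a=0\}$. The coupling constant has been absorbed into $\|\psi\|^2$. The energy is
$$\mathcal E=\langle\psi,H[A]\psi\rangle+\tfrac12\int\phi\rho+\tfrac12\|\partial_tA\|_2^2+\tfrac12\|\operatorname{curl}A\|_2^2 .$$

Let $\mathbf V^1=\{A\in\mathbf V^0:\operatorname{curl}A\in L^2,\ n\times A=0\}$, with dual $\mathbf V^{-1}$. Let $\mathsf C$ be the self-adjoint operator in $\mathbf V^0$ with quadratic form $\|\operatorname{curl}A\|_2^2$ on $\mathbf V^1$, and let $\mathbf V^2$ be its domain. If $\partial\Omega$ is smooth or empty, $\mathbf V^2=\mathbf V^1\cap H^2$. Put
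$$\mathcal Y^s=\mathcal H^s\times\mathbf V^s\times\mathbf V^{s-1},\qquad s=1,2.$$
A *weak solution* is a triple $(\psi,A,\partial_tA)\in L^\infty_{\rm loc}\mathcal Y^1$ satisfying the two evolution equations in $\mathcal H^{-1}$ and $\mathbf V^{-1}$.

Finally, the stability threshold is
$$m_*=\sup\Big\{m\ge0:\ \inf_{\|\psi\|^2=m,\ A\in\mathbf V^1}\big(\langle\psi,H[A]\psi\rangle+\tfrac12\|\operatorname{curl}A\|_2^2\big)>-\infty\Big\}.$$
**Without spin, $m_*=\infty$**, by the diamagnetic inequality. With spin, $m_*=\infty$ if $W$ is bounded below, because the kinetic energy is $\frac12\sum(\sigma_j\cdot D_j)^2$. For a one-electron atom with spin in $\mathbb R^3$, the condition $\|\psi\|^2<m_*$ is the condition $Z<Z_c$ of Fröhlich, Lieb and Loss [FLL].

### 1.2. Previous results

*One spinless particle in $\mathbb R^3$.* Guo, Nakamitsu and Strauss [GNS] constructed global weak solutions. Nakamura and Wada [NW] proved global existence and uniqueness of strong solutions. Bejenaru and Tataru [BT] proved global well-posedness in the energy space. The last two works rely on whole-space dispersive estimates for both equations.

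*Bounded domains.* Ma, Cao, Huang and Lin [MCHL] treated $N=1$, $\gamma=0$, $\nu=1$ and constructed global weak solutions in smooth domains. Their error analysis on convex polyhedra assumes uniqueness and regularity of the solution. They also state conservation of energy, although weak convergence by itself yields only an inequality. Komech [Ko] obtained energy-level estimates for a damped, driven version. I know of no uniqueness or global regularity theorem for (MS) in a three-dimensional cavity.

*Many particles.* Petersen [Pe] proved local existence and uniqueness in $H^2\times H^{3/2}\times H^{1/2}$ for spinless particles in $\mathbb R^3$.

*Spin.* Kieffer [Ki1] constructed global weak solutions of the many-body Maxwell–Pauli system in $\mathbb R^3$ under a stability assumption. In [Ki2] he asks whether energetic stability implies global well-posedness, in particular for the one-electron atom with $Z<Z_c$.

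### 1.3. New results

**Theorem 1.** *Let $(\psi_0,A_0,A_1)\in\mathcal Y^1$ with $\|\psi_0\|^2<m_*$.*

*(a) There is a global weak solution with these data. Every weak solution is continuous in time with values in $\mathcal Y^1$, and conserves $\|\psi\|$ and $\mathcal E$.*

*(b) If $\psi_0\in\mathcal H^2$, the weak solution is unique and $\psi\in L^\infty_{\rm loc}(\mathbb R;\mathcal H^2)$. If moreover $\partial\Omega$ is empty or connected, then*
$$\|\psi(t)\|_{\mathcal H^2}\le C\big(\|\psi_0\|_{\mathcal H^2}+|t|^{200}\big),$$
*where $C$ depends on the data only through $\|\psi_0\|$ and $\mathcal E$.*

*(c) If the data lie in $\mathcal Y^2$, the solution lies in $C(\mathbb R;\mathcal Y^2)$. For every $T$, the data-to-solution map is continuous from the $\mathcal Y^2$ topology to $C([-T,T];\mathcal Y^2)$.*

*(d) The data with a unique weak solution form a dense $G_\delta$ subset of $\{\|\psi_0\|^2<m_*\}\subset\mathcal Y^1$.*

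Theorem 1 gives large-data global well-posedness for the system of [MCHL], including on convex polyhedra. It makes the many-body theory global. It also answers Kieffer's question affirmatively at the $H^2$ level. It does not give uniqueness for *every* finite-energy datum, nor the higher time regularity assumed in the error estimates of [MCHL].

The proof rests on a linear theorem. For a function or vector field on $\Omega$ put
$$[v]=\|v\|_6+\|\nabla v\|_2 .$$
Call a real pair $(A,\phi)$ on $\mathbb R\times\Omega$ *admissible* if, uniformly in $t$,
$$[A]+\|\partial_tA\|_2+\|\partial_t^2A\|_{H^{-1}}+\|\phi\|_\infty+\|\partial_t\phi\|_2\le C_0. \tag{1}$$
Here $H^{-1}$ is the dual of $H^1_0$. No equation, gauge or boundary condition is imposed on $A$. Write $H(t)=H[A(t)]+\sum_j\phi(t,x_j)$. For a real vector field $b$, define $G_{A,b}$ by
$$\langle g,G_{A,b}f\rangle=\int_\Omega b\cdot\mathcal J_A(g,f).$$

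**Theorem 2.** *Let $(A,\phi)$ be admissible.*

*(i) The equation $i\partial_t\psi=H(t)\psi$ has a unitary propagator $U(t,s)$, and*
$$\|U(t,s)f\|_{\mathcal H^2}\le C\big(\|f\|_{\mathcal H^2}+|t-s|^{200}\|f\|\big).$$
*For $f\in\mathcal H^1$, the function $U(\cdot,s)f$ is continuous in $\mathcal H^1$ and is the only solution in $L^\infty_{\rm loc}\mathcal H^1$ equal to $f$ at time $s$.*

*(ii) Let $\tilde U$ be the propagator of a second admissible pair. Suppose $\|b\|_2+\|\partial_tb\|_{H^{-1}}\le C_0$ on $\mathbb R$ and $\sup_t[b]<\infty$. Then for $|t-s|\le T$,*
$$\Big|\int_s^t\langle U(r,s)g,\;G_{A(r),b(r)}\,\tilde U(r,s)f\rangle\,dr\Big|\le C_T\|g\|\,\|f\|_{\mathcal H^2}.$$
*The constants depend on the fields only through $C_0$. In particular they do not depend on $\sup_t[b]$.*

### 1.4. Method

The derivative of $\|H\psi\|^2$ contains the term $\int\partial_tA\cdot\mathcal J_A(\partial_t\psi,\psi)$. With $\partial_tA$ only in $L^2$, Sobolev embedding loses half a derivative in this term.

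We split $\psi$ by *time* frequency, into windows of length $\lambda^{14/13}$ at height $\lambda^2$. On this scale the field is a perturbation, so each piece is a quasimode of the Dirichlet Laplacian. Neighbouring windows are handled by an $L^4$ bound for quasimodes, and distant windows by the bound on $\partial_t^2A$. Both cases gain a power of $\lambda$. No dispersive estimate for Maxwell's equations and no boundary parametrix is used.

Several ingredients have precedents.

- Frequency-dependent time scales go back to [BGT, KT] and are used in [NW, BT].
- The norm $\|H\psi\|$ appears in [NW, BT], and [BT] uses the resolvent to pass between regularity levels.
- Morawetz multipliers for the Helmholtz equation appear in [PeV]. Virial identities are combined with boundary-flux bounds in [PlV, Pl].
- The use of $L^2$ bounds on small balls to improve $L^p$ bounds follows [So]. Stronger cluster estimates are known in smooth domains [SS].
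- Part (d) is a Baire category argument of the kind introduced by Orlicz for ODEs.

## 2. Preliminaries

Implicit constants may depend on $\Omega,N,W$ and $C_0$. We use the following standard facts.

- The Dirichlet Laplacian on $\Omega$ has domain $H^2\cap H^1_0$. If $\Omega$ is bounded, there is a smooth vector field $Y$ with $Y\cdot n\ge1$ a.e. on $\partial\Omega$ [Gr].
- $\mathbf V^1\subset H^1$ continuously. If $\partial\Omega$ is empty or connected, then $[A]\lesssim\|\operatorname{curl}A\|_2$ on $\mathbf V^1$ [ABDG].
- $\mathbb P:H^1_0\to\mathbf V^1$ is bounded, because $\mathbb P$ changes neither the curl nor the tangential trace.
- $(-\Delta)^{-1}:L^1\cap L^2\to L^\infty$ is bounded, because the Green function is at most $1/(4\pi|x-y|)$.

For a wave function put $|f|_j=(f,f)_j^{1/2}$, and
$$\|f\|_p=\max_j\big\||f|_j\big\|_{L^p(\Omega)},\qquad\|\nabla f\|_p=\max_j\big\||\nabla_jf|_j\big\|_{L^p(\Omega)},$$
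$$\|f\|_M=\|f\|_{\mathcal H^1}+\|f\|_\infty+\max_j\sup_{[v]\le1}\|v(x_j)\nabla_jf\|.$$
The three-dimensional Sobolev and Agmon inequalities hold for Hilbert-valued functions. Together with $\|v\nabla_jf\|\le\|v\|_6\|\nabla f\|_3$, they give the first two bounds in
$$\|f\|_M^2\lesssim\|f\|_{\mathcal H^1}\|f\|_{\mathcal H^2},\qquad\|f\|_4\lesssim\|f\|^{1/4}\|f\|_{\mathcal H^1}^{3/4},\qquad\|\nabla f\|_4^2\lesssim\|f\|_\infty\|f\|_{\mathcal H^2}. \tag{2}$$
The third follows by integrating by parts, which gives $\int|\nabla f|^4\lesssim\int|f||\nabla f|^2|\nabla^2f|$.

Define the symmetric expressions
$$\mathfrak n_0(g,f)=\|g\|_4\|\nabla f\|_4+\|\nabla g\|_4\|f\|_4+\|g\|_4\|f\|_4,$$
$$\mathfrak n_1(g,f)=\|g\|_M\|f\|_{\mathcal H^2}+\|g\|_{\mathcal H^2}\|f\|_M .$$
If $f,g$ have $\mathcal H^2$ norms $\lesssim1$ and $\mathcal H$ norms $\lesssim\beta\le1$, then (2) gives
$$\mathfrak n_0(g,f)\lesssim\beta^{3/4},\qquad\mathfrak n_1(g,f)\lesssim\beta^{1/4}. \tag{3}$$

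**Lemma 3.** *Let $[A]\le C_0$ and $\mathcal J=\mathcal J_A(g,f)$. Then*
$$\|\mathcal J\|_{L^1\cap L^{3/2}}\lesssim\|g\|_{\mathcal H^1}\|f\|_{\mathcal H^1},\qquad\|\mathcal J\|_2\lesssim\mathfrak n_0(g,f),\qquad\|\mathcal J\|_{H^1_0}\lesssim\mathfrak n_1(g,f), \tag{4}$$
$$\|G_{A,b}f\|_{\mathcal H^{-1}}\lesssim\|b\|_2\|f\|_M,\qquad\|G_{A,b}f\|\lesssim[b]\,\|f\|_M. \tag{5}$$

*Proof.* Suppressing the index $j$,
$$|\mathcal J|\lesssim|g||\nabla f|+|\nabla g||f|+|A||g||f|.$$
The first two bounds in (4) follow from the Hölder and Sobolev inequalities. For the last term in the second bound use the exponents $6,4,12$. Taking $v=|g|$ in the definition of $\|f\|_M$ gives $\|\mathcal J\|_2\lesssim\|g\|_{\mathcal H^1}\|f\|_M$, which is the first bound in (5).

Up to exchanging $f$ and $g$, the terms in $\nabla\mathcal J$ are bounded by
$$|\nabla^2g||f|,\qquad|\nabla g||\nabla f|,\qquad|\nabla A||g||f|,\qquad|A||\nabla g||f|.$$
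Each has $L^2$ norm $\lesssim\|g\|_{\mathcal H^2}\|f\|_M$; for the second take $v=|\nabla g|$. The trace of $\mathcal J$ vanishes, because every term contains an undifferentiated $f$ or $g$.

The second bound in (5) follows from
$$G_{A,b}=\sum_j\Big(b(x_j)\cdot D_j-\tfrac i2\operatorname{div}b(x_j)+\tfrac\gamma2\sigma_j\cdot\operatorname{curl}b(x_j)\Big).\qquad\square$$

Since $H[A]$ is quadratic in $A$,
$$H[A']-H[A]=-G_{(A+A')/2,\,A'-A}. \tag{6}$$
Hence, for an admissible pair, $P(t)=H(t)-H_0$ satisfies
$$\|P(t)f\|\lesssim\|f\|_M,\qquad\|(P(t)-P(s))f\|_{\mathcal H^{-1}}\lesssim|t-s|\,\|f\|_M. \tag{7}$$
By (2), $\|f\|_M\lesssim\|f\|^{1/4}\|f\|_{\mathcal H^2}^{3/4}$. So $H(t)$ is self-adjoint on $\mathcal H^2$, is uniformly bounded below, and satisfies $\|H(t)f\|+\|f\|\sim\|f\|_{\mathcal H^2}$.

If $b$ is as in Theorem 2(ii), then $G(t)=G_{A(t),b(t)}$ satisfies
$$|\langle g,G(t)f\rangle|\lesssim\mathfrak n_0(g,f),\qquad|\langle g,(G(t)-G(s))f\rangle|\lesssim|t-s|\,\mathfrak n_1(g,f). \tag{8}$$
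For the second bound, pair the increment of $b$ in $H^{-1}$ with $\mathcal J\in H^1_0$. The increment of $A$ contributes at most $C\|b\|_2\|A(t)-A(s)\|_2\|g\|_\infty\|f\|_\infty$.

## 3. Two estimates for the Helmholtz equation

In this section $f\in H^2\cap H^1_0(\Omega)$ is scalar and extended by zero. For $\tau\in\mathbb R$ put $F=(\Delta+\tau)f$ in $\Omega$, and
$$Q=\|f\|_{H^1}\big(\|F\|_2+\|f\|_{H^1}\big).$$
All constants are independent of $\tau$. Boundary terms are absent if $\Omega=\mathbb R^3$.

**Lemma 4.** *We have*
$$\|\partial_nf\|_{L^2(\partial\Omega)}^2+\|f\|_\infty^2+\sup_{y\in\mathbb R^3,\,r>0}\frac1r\int_{B(y,r)}|\nabla f|^2\lesssim Q. \tag{9}$$
*Moreover, for every $L\ge2$,*
$$\|v\nabla f\|_2\lesssim\big(Q^{1/2}\log L+L^{-1}\|f\|_{H^2(\Omega)}\big)[v]. \tag{10}$$

*Proof.* For a smooth real vector field $Y$, integration by parts gives the Rellich identity
$$\begin{aligned}\operatorname{Re}\int\partial_iY_k\,\partial_if\,\partial_k\bar f-\frac14\int(\Delta\operatorname{div}Y)|f|^2={}&\frac12\int_{\partial\Omega}(Y\cdot n)|\partial_nf|^2\\&-\operatorname{Re}\int F\big(Y\cdot\nabla\bar f+\tfrac12\bar f\operatorname{div}Y\big).\end{aligned}$$
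The terms containing $\tau$ cancel. A field with $Y\cdot n\ge1$ gives the boundary estimate in (9).

Next take $Y=\nabla a$, where $a=(|x-y|^2+r^2)^{1/2}$. Then
$$|Y|\le1,\qquad0\le\operatorname{div}Y\le\frac3{|x-y|},\qquad\nabla^2a\ge r^2a^{-3}I,\qquad-\Delta^2a=15r^4a^{-7}.$$
By Hardy's inequality and the boundary estimate, the right side of the identity is $O(Q)$. Both terms on the left are nonnegative. The first gives the bound on balls. The second tends to a positive multiple of $|f(y)|^2$ as $r\to0$. This proves (9).

For (10), extend $v$ to $\mathbb R^3$ and take a Littlewood–Paley decomposition
$$v=v_{\rm lo}+\sum_{1<2^n\le L^4}v_n+v_{\rm hi}.$$
We have $\|v_{\rm lo}\|_\infty\lesssim[v]$ and $\|v_{\rm hi}\|_4\lesssim L^{-1}[v]$, which handles these two terms. For a grid of cubes $q$ of side $2^{-n}$, Bernstein's inequality gives
$$\sum_q\sup_q|v_n|^2\lesssim2^{3n}\|v_n\|_2^2\lesssim2^n[v]^2 .$$
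By (9), $\int_q|\nabla f|^2\lesssim2^{-n}Q$. Hence $\|v_n\nabla f\|_2\lesssim Q^{1/2}[v]$, and there are $O(\log L)$ such terms. $\square$

**Lemma 5.** *If $1\le\lambda\le\kappa\le\lambda^2$ and $\tau\le2\lambda^2$, then*
$$\|f\|_4\lesssim\lambda^{1/12}\kappa^{1/3}\big(\|f\|_2+\kappa^{-1}\|F\|_2\big).$$

*Proof.* Normalize the bracket to be $1$. Then $\|\nabla f\|_2^2\le\max(\tau,0)+\kappa$. If $\tau\le\kappa$, the Gagliardo–Nirenberg inequality gives $\|f\|_4\lesssim\kappa^{3/8}\le\lambda^{1/12}\kappa^{1/3}$.

Otherwise put $\mu=\sqrt\tau$. Then $\mu\lesssim\kappa\le\mu^2$, $\|f\|_{H^1}\lesssim\mu$ and $Q\lesssim\mu\kappa$. Set
$$R=(\mu\kappa)^{-1/3}\in[\mu^{-1},1].$$

*Step 1: an estimate in $\mathbb R^3$.* Let $\|h\|_-=\|(1-\mu^{-2}\Delta)^{-1/2}h\|_{L^2(\mathbb R^3)}$. We claim that for $u\in H^1(\mathbb R^3)$,
$$\|u\|_4\lesssim\mu^{1/4}R^{-1/2}\Big(\|u\|_2+\frac R\mu\|(\Delta+\mu^2)u\|_-\Big). \tag{11}$$
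The Stein–Tomas theorem [St] on the sphere $S_r$ of radius $r$ says that
$$\Big\|\int_{S_r}e^{ix\cdot\xi}g(\xi)\,dS\Big\|_{L^4(\mathbb R^3)}\lesssim r^{1/4}\|g\|_{L^2(S_r)}.$$
So the part of $u$ with $|\xi|\le2\mu$ has $L^4$ norm $\lesssim\mu^{1/4}\int_0^{2\mu}\|\hat u\|_{L^2(S_r)}\,dr$. Cauchy–Schwarz with the weight $1+R^2(r-\mu)^2$ bounds this by the right side of (11).

By the embedding $\dot H^{3/4}\subset L^4$, the part with $|\xi|>2\mu$ has $L^4$ norm $\lesssim\mu^{-5/4}\|(\Delta+\mu^2)u\|_-$. This suffices because $R\ge\mu^{-1}$.

*Step 2: localization.* Let $\eta_q$ be a smooth partition of unity at scale $R$, supported in cubes $q$ of side $\sim R$ with bounded overlap. In $\mathbb R^3$,
$$(\Delta+\mu^2)(\eta_qf)=\eta_qF+2\nabla\eta_q\cdot\nabla f+(\Delta\eta_q)f-\eta_q\,\partial_nf\,dS .$$
The trace inequality $\|v\|_{L^2(\partial\Omega)}^2\lesssim\|v\|_2\|v\|_{H^1}$ gives $\|h\,dS\|_-\lesssim\mu^{1/2}\|h\|_{L^2(\partial\Omega)}$ by duality. Thus (11) yields
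$$\|\eta_qf\|_4\lesssim\mu^{1/4}R^{-1/2}(\alpha_q+\beta_q),$$
where
$$\alpha_q=\|f\|_{L^2(q)}+\mu^{-1}\|\nabla f\|_{L^2(q)},\qquad\beta_q=\frac R\mu\big(\|F\|_{L^2(q)}+\mu^{1/2}\|\partial_nf\|_{L^2(q\cap\partial\Omega)}\big).$$
Clearly $\sum\alpha_q^2\lesssim1$. By (9), $\sum\beta_q^2\lesssim(R/\mu)^2(\kappa^2+\mu Q)\lesssim R^2\kappa$.

To bound a single $\alpha_q$, test the equation against $\chi^2\bar f$, where $\chi$ is a cutoff at scale $R$ equal to $1$ on $q$. By (9),
$$\mu^2\int\chi^2|f|^2\lesssim\int_{\operatorname{supp}\chi}|\nabla f|^2+R\|f\|_\infty^2+\mu^{-2}\|F\|_2^2\lesssim RQ+\kappa\lesssim R\mu\kappa .$$
So $\sup_q\alpha_q^2\lesssim R\kappa/\mu$. Summing fourth powers,
$$\|f\|_4^4\lesssim\mu R^{-2}\big(R\kappa/\mu+R^4\kappa^2\big)=2\mu^{1/3}\kappa^{4/3}.\qquad\square$$

## 4. Time-frequency windows

For $k\in\mathbb Z$ put $\langle k\rangle=2+|k|$ and
$$\tau_k=\operatorname{sgn}(k)|k|^{13/6},\qquad w_k=\langle k\rangle^{1/12},\qquad\lambda_k=w_k^{13},\qquad\kappa_k=\lambda_kw_k .$$
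The interval $I_k=[\tau_{k-1},\tau_{k+1}]$ has length $\sim\kappa_k$, and $1+|\tau|\sim\lambda_k^2$ on it. Also
$$\frac{\lambda_k^2}{\kappa_k}=\frac{\lambda_k}{w_k}=\langle k\rangle,\qquad d_{kl}:=\operatorname{dist}(I_k,I_l)\sim|k-l|\max(\kappa_k,\kappa_l)\quad\text{if }|k-l|\ge3. \tag{12}$$
Choose a smooth partition of unity $\chi_k\ge0$ with $\operatorname{supp}\chi_k\subset I_k$, and let $\Pi_k=\chi_k(i\partial_t)$.

The operator $T_k=(1+H_0)^{1/2}(\lambda_k^2+H_0)^{-1}$ satisfies
$$\|T_kF\|\lesssim\lambda_k^{-1-s}\|F\|_{\mathcal H^s},\qquad s=-1,0,1. \tag{13}$$
Define a Hilbert norm on $\mathcal H^2$ by
$$\|f\|_{(k)}^2=\|f\|_{\mathcal H^2}^2+\lambda_k^4\|f\|^2+\lambda_k^4w_k^{-2}\|T_k(H_0-\tau_k)f\|^2 .$$

**Lemma 6.** *If $\|f\|_{(k)}\le1$, then*
$$\|f\|_M\lesssim m_k:=\lambda_k^{-1}w_k^{2/3},\qquad\|f\|_4\lesssim\lambda_k^{-19/12}w_k^{1/3},\qquad\|\nabla f\|_4\lesssim\lambda_k^{-1/2}w_k^{1/4}.$$

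*Proof.* For bounded $k$ this follows from (2). Let $|k|$ be large and drop the index. Write $f=f'+f''$, where $f'$ is the spectral projection of $f$ to $\{|H_0-\tau|\le\lambda^2/4\}$.

On the complementary spectral set, $|H_0-\tau|\gtrsim\lambda^2+H_0$. Hence $\|f''\|_{\mathcal H^1}\lesssim w\lambda^{-2}$. By (2),
$$\|f''\|_M\lesssim\lambda^{-1}w^{1/2},\qquad\|f''\|_4\lesssim w\lambda^{-2}\le\lambda^{-19/12}w^{1/3}.$$

On the spectral support of $f'$ we have $H_0\sim\lambda^2$. Therefore
$$\|f'\|+\lambda^{-1}\|f'\|_{\mathcal H^1}+\kappa^{-1}\|(H_0-\tau)f'\|\lesssim\lambda^{-2}.$$
Fix $j$. By the spectral theorem, represent the nonnegative operator $-\frac12\sum_{i\ne j}\Delta_i$, acting on spin and the other variables, as multiplication by a function $e(\omega)\ge0$ on a measure space. Then $f'$ becomes a family of scalar functions $f_\omega$ on $\Omega$, and $-2(H_0-\tau)$ acts as $\Delta+2(\tau-e(\omega))$.

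Apply Lemma 4 with $L=\lambda$, and Lemma 5, to each $f_\omega$. By Cauchy–Schwarz,
$$\int Q_\omega\,d\omega\lesssim\lambda^{-1}(\kappa\lambda^{-2}+\lambda^{-1})\lesssim w\lambda^{-2}.$$
Square the resulting estimates, integrate in $\omega$, and use Minkowski's inequality. This gives
$$\|f'\|_\infty\lesssim\lambda^{-1}w^{1/2},\qquad\|f'\|_M\lesssim\lambda^{-1}w^{1/2}\log\lambda,\qquad\|f'\|_4\lesssim\lambda^{-2}\lambda^{1/12}\kappa^{1/3}.$$
The first two claims follow, and so does $\|f\|_\infty\lesssim\lambda^{-1}w^{1/2}$. The third claim then follows from (2). $\square$

For $\Psi:\mathbb R\to\mathcal H^2$ define
$$y_k(\Psi)^2=\int_{\mathbb R}\|\Pi_k\Psi(t)\|_{(k)}^2\,dt,\qquad\|\Psi\|_X=\|\Psi\|_{L^\infty\mathcal H^2}+\|\partial_t\Psi\|_{L^\infty\mathcal H}+\Big(\sum_ky_k(\Psi)^2\Big)^{1/2}.$$

**Proposition 7.** *Let $(A,\phi)$ be admissible. Let $\Psi$ be supported in a time interval of length $3$, and let $(i\partial_t-H)\Psi=F$. Then*
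$$\|\Psi\|_X\lesssim\|\Psi\|_{L^\infty\mathcal H^2}+\|F\|_{L^\infty\mathcal H^1}.$$

*Proof.* Normalize the right side to be $1$. The equation bounds $\partial_t\Psi$ in $L^\infty\mathcal H$. Put $\Psi_k=\Pi_k\Psi$, $y_k=y_k(\Psi)$ and
$$n_k=\|\Psi_k\|_{L^2\mathcal H^2}+\lambda_k^2\|\Psi_k\|_{L^2\mathcal H}+\|\Pi_kF\|_{L^2\mathcal H^1}.$$
By Plancherel, $\sum n_k^2\lesssim1$. Since $\|T_k(H_0-\tau_k)f\|\lesssim\|f\|_{\mathcal H^1}$, we have the preliminary bound $y_k\lesssim\langle k\rangle n_k$.

The equation gives
$$(H_0-\tau_k)\Psi_k=(i\partial_t-\tau_k)\Psi_k-\Pi_kF-\sum_l\Pi_k(P\Psi_l).$$
Apply $\lambda_k^2w_k^{-1}T_k$ and take the norm in $L^2\mathcal H$. By (13), the first two terms contribute $O(n_k)$.

*Terms with $|k-l|\le2$.* By (7), (13) and Lemma 6, each contributes
$$\lesssim\lambda_kw_k^{-1}m_ly_l\sim w_l^{-1/3}y_l .$$

*Terms with $|k-l|\ge3$.* Fix $l$. Convolve $P$ in time with a Schwartz kernel of integral $1$, rescaled to have Fourier support in $|\tau|\le c\kappa_l$. Let $P^\sharp$ be $P$ minus this convolution. For small $c$, (12) gives $\Pi_k(P\Psi_l)=\Pi_k(P^\sharp\Psi_l)$.

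By (7), $\|P^\sharp f\|_{\mathcal H^{-1}}\lesssim\kappa_l^{-1}\|f\|_M$, and $P^\sharp$ obeys the same Lipschitz bound as $P$. The multiplier $i\partial_t-\tau_l$ is $O(\kappa_l)$ on $I_l$. So the product rule and Lemma 6 give
$$\|(i\partial_t-\tau_l)(P^\sharp\Psi_l)\|_{L^2\mathcal H^{-1}}\lesssim m_ly_l .$$
By Plancherel there are numbers $c_{kl}\ge0$ with
$$\|\Pi_k(P\Psi_l)\|_{L^2\mathcal H^{-1}}\le c_{kl}\frac{m_ly_l}{d_{kl}},\qquad\sup_l\sum_kc_{kl}^2\lesssim1 .$$

*Summation.* Put $c_{kl}=1$ for $|k-l|\le2$. Since $m_l=\langle l\rangle^{-1}w_l^{-1/3}$, the relations (12) and (13) give
$$y_k\lesssim n_k+\sum_l\frac{\langle k\rangle}{\langle l\rangle\langle k-l\rangle}\,c_{kl}\,w_l^{-1/3}y_l .$$
Let $\omega_k=\min(1,L/\langle k\rangle)$. By the preliminary bound, $\sum\omega_k^2y_k^2<\infty$. Uniformly in $L\ge1$,
$$\frac{\omega_k\langle k\rangle}{\omega_l\langle l\rangle\langle k-l\rangle}\le\frac{\max(1,\langle k\rangle/\langle l\rangle)}{\langle k-l\rangle}\le\frac1{\langle k-l\rangle}+\frac1{\langle l\rangle}.$$
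The right side is square summable in $l$, uniformly in $k$. Cauchy–Schwarz in $l$, followed by summation in $k$, gives
$$\sum_k\omega_k^2y_k^2\lesssim1+\sum_lw_l^{-2/3}\omega_l^2y_l^2 .$$
The terms with $|l|$ above a fixed constant are absorbed on the left. The remaining terms are $O(1)$ by the preliminary bound. Let $L\to\infty$. $\square$

**Proposition 8.** *Let $G(t)$ be a bounded family of operators $\mathcal H^2\to\mathcal H$ satisfying (8). Suppose $\|\Phi\|_X,\|\Psi\|_X\le1$ and $\|\Phi\|_{L^\infty\mathcal H},\|\Psi\|_{L^\infty\mathcal H}\le\varepsilon\le1$. Then for every interval $I$ of length at most $1$,*
$$\Big|\int_I\langle\partial_t\Phi,G\Psi\rangle\,dt\Big|\lesssim\varepsilon^\delta,\qquad\delta=\tfrac1{200}.$$
*The constant depends on $G$ only through (8).*

*Proof. Step 1: dyadic reduction.* For $n\ge0$ let $S_n=s(4^{-n}i\partial_t)$, where $s\in C_c^\infty(\mathbb R)$ equals $1$ near $0$. Put $S_{-1}=0$ and $\Delta_n=S_n-S_{n-1}$. By approximation we may assume that $\Phi$ and $\Psi$ have compact Fourier support in time. Then all sums below are finite, and
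$$\langle\partial_t\Phi,G\Psi\rangle=\sum_n\langle\partial_t\Delta_n\Phi,G(1-S_{n-1})\Psi\rangle+\sum_n\langle\partial_t(1-S_n)\Phi,G\Delta_n\Psi\rangle .$$

Write $\lambda=2^n$ and $\beta=\min(\lambda^{-2},\varepsilon)$. Apply any of $\Delta_n$, $\lambda^{-2}\partial_t\Delta_n$, $1-S_n$ or $1-S_{n-1}$ to $\Phi$ or $\Psi$. The result is $O(1)$ in $L^\infty\mathcal H^2$ and $O(\beta)$ in $L^\infty\mathcal H$.

Integrate the second sum by parts on $I$. By (3) and (8), the boundary terms and the term in which the derivative falls on $G$ are $O(\beta^{1/4})$. Their sum over $n$ is $O(\varepsilon^{1/8})$.

The hypotheses (8) are symmetric in $f$ and $g$. Up to this symmetry, each remaining term has the form
$$B_\lambda=\lambda^2\int_I\langle Y,GZ\rangle\,dt .$$
Here $Y$ is $\lambda^{-2}\partial_t\Delta_n$ applied to one of $\Phi,\Psi$, and $Z$ is $1-S_n$ or $1-S_{n-1}$ applied to the other. By (3),
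$$\lambda^2|\langle Y,GZ\rangle|\lesssim\min(\lambda^{1/2},\lambda^2\varepsilon^{3/4}). \tag{14}$$
We shall prove that $|B_\lambda|\lesssim\lambda^{-1/40}$. This is enough, because
$$\min(\lambda^{-1/40},\lambda^2\varepsilon^{3/4})\le(\lambda^{-1/40})^{99/100}(\lambda^2\varepsilon^{3/4})^{1/100},$$
and the right side sums over dyadic $\lambda$ to $O(\varepsilon^{3/400})$.

*Step 2: windows.* Replace $1_I$ by $\vartheta(t)=\min(1,\lambda\operatorname{dist}(t,I^c))$. By (14), the error is $O(\lambda^{-1/2})$.

Expand $Y=\sum Y_k$ and $Z=\sum Z_l$, with $Y_k=\Pi_kY$ and $Z_l=\Pi_lZ$. Only indices with $\lambda_k\sim\lambda$ and $\lambda_l\gtrsim\lambda$ occur. By Plancherel, the sequences $y_k=y_k(Y)$ and $z_l=y_l(Z)$ have $\ell^2$ norms $O(1)$. Put $w=\lambda^{1/13}$ and $\kappa=\lambda w$. For these indices, Lemma 6 gives
$$\mathfrak n_0(g,f)\lesssim\lambda^{-2}w^{-1/2}\|g\|_{(k)}\|f\|_{(l)},\qquad\mathfrak n_1(g,f)\lesssim\lambda^{-1}w^{2/3}\|g\|_{(k)}\|f\|_{(l)}. \tag{15}$$
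In the first bound we used $\lambda^{-25/12}w^{7/12}=\lambda^{-2}w^{-1/2}$. That bound shows that the pairs with $|k-l|\le2$ contribute $O(w^{-1/2})$ to $B_\lambda$.

Let $|k-l|\ge3$. For fixed $g,f$, the function $t\mapsto\vartheta(t)\langle g,G(t)f\rangle$ has Lipschitz constant
$$\lesssim\mathfrak n_1(g,f)+\lambda\,\mathfrak n_0(g,f)\lesssim\lambda^{-1}w^{2/3}\|g\|_{(k)}\|f\|_{(l)}.$$
Convolve $\vartheta G$ with a Schwartz kernel of integral $1$, rescaled to have Fourier support in $|\tau|\le d_{kl}/2$. By Fourier support, this convolution contributes nothing to $\int\vartheta\langle Y_k,GZ_l\rangle\,dt$. The remainder is bounded by $d_{kl}^{-1}$ times the Lipschitz constant. Hence
$$\lambda^2\Big|\int\vartheta\langle Y_k,GZ_l\rangle\,dt\Big|\lesssim\frac{\lambda w^{2/3}}{d_{kl}}\,y_kz_l\lesssim w^{-1/3}\frac{\kappa}{\kappa_l|k-l|}\,y_kz_l .$$
Since $\kappa/\kappa_l\sim(\langle k\rangle/\langle l\rangle)^{7/6}\lesssim1$, the last fraction has row and column sums $O(\log2\lambda)$. Schur's test gives
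$$|B_\lambda|\lesssim w^{-1/3}\log2\lambda=\lambda^{-1/39}\log2\lambda\lesssim\lambda^{-1/40}.\qquad\square$$

## 5. Proof of Theorem 2

**Two identities.** Let $z,\psi\in L^\infty_{\rm loc}\mathcal H^2$ solve $i\partial_tu=Hu$. They are locally Lipschitz in $\mathcal H$ and weakly continuous in $\mathcal H^2$. The increment of $\langle z,H\psi\rangle$ from $s$ to $t$ equals
$$\langle z(t),(H(t)-H(s))\psi(t)\rangle+\langle z(t)-z(s),H(s)\psi(t)\rangle+\langle H(s)z(s),\psi(t)-\psi(s)\rangle .$$
This is $O(|t-s|)$. After division by $t-s$, the last two terms cancel in the limit for a.e. $s$. By (6),
$$\frac d{dt}\langle z,H\psi\rangle=\langle z,\dot H\psi\rangle,\qquad\dot H=-G_{A,\partial_tA}+\sum_j\partial_t\phi(x_j). \tag{16}$$
Suppose in addition that $[\partial_tA]$ is locally bounded and that the propagator exists on $\mathcal H^2$. Then $\dot H\psi\in L^\infty_{\rm loc}\mathcal H$. Taking $z=U(\cdot,t)g$ in (16) gives
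$$H(t)\psi(t)=U(t,s)H(s)\psi(s)+\int_s^tU(t,r)\dot H(r)\psi(r)\,dr. \tag{17}$$

**Part (i) for regular coefficients.** Assume first that $A$ and $\phi$ are smooth in time, in the norms $[\cdot]$ and $L^\infty$, and are constant for large positive and large negative times. Kato's theorem [Ka] applies to a family of self-adjoint operators that is $C^1$ as a map into $\mathcal L(\mathcal H^2,\mathcal H)$. It gives a unitary propagator with $U(\cdot,s)f\in C\mathcal H^2\cap C^1\mathcal H$ for $f\in\mathcal H^2$.

Take $s=0$, $\|f\|=1$ and $\psi=U(\cdot,0)f$. The function
$$e(t)=1+\|H\psi\|^2\sim\|\psi\|_{\mathcal H^2}^2$$
is bounded on $\mathbb R$. By (17), $e'=2\operatorname{Re}\langle i\partial_t\psi,\dot H\psi\rangle$.

Let $I=[t_1,t_2]$ have length at most $1$. Let $I^*$ be its unit neighbourhood, and let $\mathcal N^2=\sup_{I^*}e$. Take a smooth cutoff $\theta$ equal to $1$ on $I$ and supported in $I^*$. Proposition 7 gives $\|\theta\psi\|_X\lesssim\mathcal N$.

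Apply Proposition 8 with $G=G_{A,\partial_tA}$, $\Phi=\Psi=\theta\psi/(C\mathcal N)$ and $\varepsilon=1/\mathcal N$. The term containing $\partial_t\phi$ is at most $C\|H\psi\|\,\|\psi\|_\infty\lesssim\mathcal N^{7/4}$. Hence
$$|e(t_2)-e(t_1)|\lesssim\mathcal N^{2-\delta}.$$
Let $h(t)=e(0)+(1+|t|)^{2/\delta}$ and $\mathcal S=\sup_{\mathbb R}e/h<\infty$. Summing over unit intervals,
$$e(t)\le e(0)+C(1+|t|)(\mathcal Sh(t))^{1-\delta/2}\le(1+C\mathcal S^{1-\delta/2})\,h(t).$$
So $\mathcal S\le1+C\mathcal S^{1-\delta/2}$, whence $\mathcal S\lesssim1$. This is the bound in (i).

**Part (i) in general.** Mollify $(A,\phi)$ in time at scale $1/n$. Then compose with a smooth change of time that is the identity on $[-n,n]$, is constant near $\pm\infty$, and has uniformly bounded first and second derivatives. The resulting pairs are regular in the above sense and satisfy (1) uniformly.

By (5) and (6), their Hamiltonians converge to $H$ in $\mathcal L(\mathcal H^2,\mathcal H^{-1})$, locally uniformly in time. For $f\in\mathcal H^2$, a weak-$*$ limit of their solutions therefore solves the equation and satisfies the bound.

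Any solution in $L^\infty_{\rm loc}\mathcal H^1$ has $\partial_t\psi\in L^\infty_{\rm loc}\mathcal H^{-1}$. So $\frac d{dt}\|\psi\|^2=2\operatorname{Im}\langle\psi,H\psi\rangle=0$. This gives uniqueness, the group law, and the unitary extension to $\mathcal H$. By interpolation, $U$ is locally bounded on $\mathcal H^1$. By density, $U(\cdot,s)f$ is a solution in $C\mathcal H^1$ for every $f\in\mathcal H^1$.

**Part (ii).** By (i) and density, we may assume that $|t-s|\le1$, $g\in\mathcal H^2$ and $\|g\|=\|f\|_{\mathcal H^2}=1$. Put $z=U(\cdot,s)g$ and $\psi=\tilde U(\cdot,s)f$.

For a large constant $c$, the resolvent $\mathcal R=(H+c)^{-1}$ is uniformly bounded from $\mathcal H$ to $\mathcal H^2$ and from $\mathcal H^{-1}$ to $\mathcal H^1$. By (7) and the resolvent identity, it is Lipschitz in time as a map $\mathcal H\to\mathcal H^1$. Hence $\zeta=\mathcal Rz$ satisfies
$$i\partial_t\zeta=H\zeta+F,\qquad\|\zeta\|_{L^\infty\mathcal H^2}+\|F\|_{L^\infty\mathcal H^1}\lesssim1 .$$
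With $\theta$ a cutoff as before, Proposition 7 gives $\|\theta\zeta\|_X+\|\theta\psi\|_X\lesssim1$. Now write
$$z=i\partial_t\zeta+(c\zeta-F).$$
Proposition 8 bounds the contribution of the first term. The second term is bounded in $\mathcal H^1$, so the first estimate in (5) bounds its contribution. $\square$

## 6. Proof of Theorem 1

### 6.1. Weak solutions have admissible fields

Consider a weak solution on a compact interval. Then $\rho$ is bounded in $L^1\cap L^3$, so $\phi$ is bounded. By (4), $J$ is bounded in $L^{6/5}$. Testing Maxwell's equation against $\mathbb Pv$, with $v\in H^1_0$, gives
$$\|\partial_t^2A\|_{H^{-1}}\lesssim\|\operatorname{curl}A\|_2+\|J\|_{6/5}.$$

For smooth $\xi$ that is bounded with bounded gradient, the Schrödinger equation gives $\frac d{dt}\int\xi\rho=\int J\cdot\nabla\xi$. The spin current does not contribute, since it is the curl of a field with zero trace. Take $\xi=(-\Delta)^{-1}h$ with $h\in C_c^\infty(\Omega)$, approximating in $H^2$ when $\Omega$ is bounded. Since $\|\nabla\xi\|_6\lesssim\|h\|_2$, we find that $\partial_t\phi$ is a linear function of $J$ with
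$$\|\partial_t\phi\|_2\lesssim\|J\|_{6/5}. \tag{18}$$

So (1) holds on the interval. Extend $A$ slightly past each endpoint by the reflection $A(t_0-t)=3A(t_0+t)-2A(t_0+2t)$, and then to $\mathbb R$ by a smooth change of time. Extend $\phi$ by its endpoint values. This gives an admissible pair.

By Theorem 2(i), $\psi=U(\cdot,0)\psi_0$. Hence $\psi\in C\mathcal H^1$ and $\|\psi\|$ is constant. Moreover, **every weak solution with $\psi_0\in\mathcal H^2$ has $\psi\in L^\infty_{\rm loc}\mathcal H^2$.**

### 6.2. Conservation of energy

Fix $T$. Let $E_n=1_{[0,n]}(\mathsf C)$ and $b_n=E_n\partial_tA$. The projections $E_n$ are contractions on $\mathbf V^0$ and $\mathbf V^{-1}$. So the fields $b_n$ satisfy the hypotheses of Theorem 2(ii), with a constant $C_0$ independent of $n$. Define Hermitian forms on $\mathcal H^1$ by
$$q_n(g,f)=\int_0^T\!\!\int_\Omega b_n\cdot\mathcal J_A\big(U(t,0)g,U(t,0)f\big).$$
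By Theorem 2(ii), they are uniformly bounded on $\mathcal H\times\mathcal H^2$ and on $\mathcal H^2\times\mathcal H$. By interpolation they are uniformly bounded on $\mathcal H^1\times\mathcal H^1$.

For $f\in\mathcal H^2$ let $u=U(\cdot,0)f$, with density $\rho_u$. Its current is bounded in $L^2$. Dominated convergence and (16) give
$$\lim_nq_n(f,f)=-\langle u,Hu\rangle\Big|_0^T+\int_0^T\!\!\int\rho_u\,\partial_t\phi . \tag{19}$$
The right side is continuous in $f\in\mathcal H^1$. By the uniform bound on $q_n$, (19) holds for every $f\in\mathcal H^1$.

Take $f=\psi_0$. Testing Maxwell's equation against $b_n$ shows that $q_n(\psi_0,\psi_0)$ is the increment of
$$\tfrac12\big(\|E_n\partial_tA\|_2^2+\|\operatorname{curl}E_nA\|_2^2\big).$$
It therefore converges to the increment of the field energy. By symmetry of $(-\Delta)^{-1}$, $\int\rho\,\partial_t\phi=\frac12\frac d{dt}\int\phi\rho$. Thus (19) says that $\mathcal E(T)=\mathcal E(0)$.

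The first two terms of $\mathcal E$ are continuous in time, by (7) and $\psi\in C\mathcal H^1$. So the field energy is continuous as well. Combined with weak continuity, this gives $(A,\partial_tA)\in C(\mathbf V^1\times\mathbf V^0)$.

### 6.3. A priori bounds and existence

Suppose $\|\psi\|^2\le m<m_*$ and $\mathcal E$ is bounded above. Choose $m'>m$ at which the infimum in the definition of $m_*$ is finite. Rescaling $\psi$ gives
$$\langle\psi,H[A]\psi\rangle\ge-C-\frac m{2m'}\|\operatorname{curl}A\|_2^2 .$$
Since $\int\phi\rho\ge0$, the energy bounds $\|\operatorname{curl}A\|_2$ and $\|\partial_tA\|_2$.

Let $d^2=\sum_j\|D_j\psi\|^2$. The diamagnetic and Gagliardo–Nirenberg inequalities bound the spin term by $Cd^{3/2}$ and the $W$ term by $C(1+d)$. So $d$ is bounded. Finally,
$$\|A(t)\|_2\le\|A_0\|_2+C|t|,\qquad\|\nabla_j\psi\|\le d+C\|A\|_6\|\nabla_j\psi\|^{1/2}.$$
Thus the conservation laws bound the solution in $\mathcal Y^1$ on bounded time intervals.

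If $\partial\Omega$ is empty or connected, $[A]\lesssim\|\operatorname{curl}A\|_2$. Then (1) holds uniformly on $\mathbb R$ for any global weak solution, and Theorem 2(i) gives the growth bound in (b).

For existence we use Galerkin's method, as in [MCHL]. Take increasing finite-dimensional subspaces of $\mathcal H^1$ and $\mathbf V^1$ with dense unions, containing $\psi_0$ and $A_0$. Project the two evolution equations and $A_1$ orthogonally in $L^2$, and keep $\phi^n=\nu(-\Delta)^{-1}\rho^n$. These ODEs conserve $\|\psi^n\|$ and $\mathcal E$. Their solutions are therefore global and uniformly bounded in $\mathcal Y^1$ on bounded intervals.

The pairings of these solutions with a fixed Galerkin test vector are uniformly Lipschitz in time. So a subsequence converges weakly in $\mathcal Y^1$, locally uniformly in $t$. By Rellich's theorem, $\psi^n$ and $A^n$ converge strongly in $L^2$ on bounded spatial sets. We may also assume that $\phi^n\to\phi$ weak-$*$ in $L^\infty$ on bounded time intervals. This suffices to pass to the limit in the Schrödinger equation.

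The limit equation conserves the $\mathcal H$ norm, so $\|\psi(t)\|=\lim\|\psi^n(t)\|$. Hence $\psi^n\to\psi$ in $C_{\rm loc}\mathcal H$, also when $\Omega=\mathbb R^3$. It follows that $\rho^n\to\rho$ in $L^1\cap L^2$ and $J^n\rightharpoonup J$ in $L^{6/5}$. The other two equations now pass to the limit. This proves (a).

### 6.4. Uniqueness

Let $(\psi,A)$ and $(\tilde\psi,\tilde A)$ be weak solutions on $[0,T]$ with $\psi_0,\tilde\psi_0\in\mathcal H^2$. By §6.1, both wave functions are bounded in $\mathcal H^2$. Put $u=\tilde\psi-\psi$, $a=\tilde A-A$ and
$$\mathcal D(t)=\|u\|+\|a\|_{\mathbf V^1}+\|\partial_ta\|_2 .$$
We claim that
$$\sup_{[0,T]}\mathcal D\le C\,\mathcal D(0), \tag{20}$$
where $C$ depends only on $T$ and on the bounds for the two solutions in $\mathcal H^2\times\mathbf V^1\times\mathbf V^0$.

We have $\|\tilde\phi-\phi\|_\infty\lesssim\|\tilde\rho-\rho\|_{L^1\cap L^2}\lesssim\|u\|$. By (5) and (6), $S=(\tilde H-H)\tilde\psi$ satisfies $\|S\|\lesssim\mathcal D$. Duhamel's formula reads
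$$u(t)=U(t,0)u(0)-i\int_0^tU(t,s)S(s)\,ds. \tag{21}$$
So $\|u(t)\|\lesssim\mathcal D(0)+\int_0^t\mathcal D$.

For the field, write
$$\tilde J-J=-\tilde\rho\,a+\operatorname{Re}\mathcal J_A(u,\tilde\psi+\psi).$$
Pair Duhamel's formula for $\partial_ta(t)$, or for $\mathsf C^{1/2}a(t)$, with $h\in\mathbf V^1$ such that $\|h\|_2\le1$. The free part is $O(\mathcal D(0))$. The other part is $\int_0^t\!\int b\cdot(\tilde J-J)$, where respectively
$$b(r)=\cos\big((t-r)\mathsf C^{1/2}\big)h\qquad\text{or}\qquad b(r)=\sin\big((t-r)\mathsf C^{1/2}\big)h .$$
These fields satisfy $\|b\|_2+\|\partial_rb\|_{H^{-1}}\lesssim1$ and $\sup_r[b]<\infty$.

The first term of $\tilde J-J$ obeys $\|\tilde\rho a\|_2\le\|\tilde\rho\|_3\|a\|_6\lesssim\mathcal D$. In the second, insert (21), use Fubini, and apply Theorem 2(ii) on each interval $[s,t]$. This gives
$$\Big|\int_0^t\langle u,G_{A,b}(\tilde\psi+\psi)\rangle\,dr\Big|\lesssim\|u(0)\|+\int_0^t\|S(s)\|\,ds .$$
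Take the supremum over $h$, and bound $\|a\|_2$ by integrating $\partial_ta$. We obtain $\mathcal D(t)\lesssim\mathcal D(0)+\int_0^t\mathcal D$, and Gronwall's lemma gives (20). Negative times are treated in the same way. This proves (b).

### 6.5. Strong solutions and continuous dependence

Let the data lie in $\mathcal Y^2$. By (b) and (4), $J\in L^\infty_{\rm loc}H^1_0$, so $\mathbb PJ\in L^\infty_{\rm loc}\mathbf V^1$. Duhamel's formula for the wave equation gives $(A,\partial_tA)\in C(\mathbf V^2\times\mathbf V^1)$.

Now (17) applies and shows that $H\psi\in C\mathcal H$. Since $H$ is continuous in $\mathcal L(\mathcal H^2,\mathcal H)$, we get $\psi\in C\mathcal H^2$.

Next let a sequence of data converge in $\mathcal Y^2$. Let $\mathcal D_n(t)$ be the $\mathcal Y^2$ distance between the $n$-th solution and the solution with the limiting data. All these solutions are uniformly bounded in $\mathcal Y^2$ on $[-T,T]$.

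By (20), $\psi^n\to\psi$ in $C\mathcal H$, and $H^n\to H$ uniformly in $\mathcal L(\mathcal H^2,\mathcal H)$. Duhamel's formula on $\mathcal H^2$ data, and then density, show that $U^n(t,s)\to U(t,s)$ strongly on $\mathcal H$, uniformly in $t$ and $s$. Lemma 3 and (18) give
$$\|J^n-J\|_{H^1_0}+\|\dot H^n\psi^n-\dot H\psi\|\lesssim\mathcal D_n .$$
Subtracting the formulas (17), and the Duhamel formulas for the fields, yields
$$\mathcal D_n(t)\le o(1)+C\Big|\int_0^t\mathcal D_n\Big|$$
uniformly on $[-T,T]$. Gronwall's lemma proves (c).

### 6.6. Generic uniqueness

For a datum $y\in\mathcal O=\{\|\psi_0\|^2<m_*\}$, let $d_T(y)$ be the supremum of $\|\psi-\tilde\psi\|_{C([-T,T];\mathcal H)}$ over pairs of weak solutions with datum $y$.

Suppose $y_n\to y$ in $\mathcal O$. By §6.2 and §6.3, all weak solutions with data $y_n$ are uniformly bounded in $\mathcal Y^1$ on bounded intervals. The compactness argument of §6.3 applies to any sequence of them. It gives a subsequence converging to a weak solution with datum $y$, with the wave functions converging in $C_{\rm loc}\mathcal H$. Thus $d_T$ is upper semicontinuous.

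It follows that $\bigcap_{T,n\in\mathbb N}\{d_T<1/n\}$ is a $G_\delta$ set. It is dense by (b).

This set is exactly the set of data with a unique weak solution, because $\psi$ and the data determine $A$. Indeed, the difference $a$ of two such fields solves $\partial_t^2a+\mathsf Ca=-\mathbb P(\rho a)$ with zero data. Since $\|\rho a\|_2\lesssim\|a\|_{\mathbf V^1}$, it vanishes. This proves (d). $\square$
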